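\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\title[Eigenvalue multiplicities of ellipses and ellipsoids]{Lattice points and eigenvalue multiplicities of ellipses and ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the multiplicity of an eigenvalue $\lambda$ of the Laplacian is $O(\log^9\lambda)$ on every non-circular ellipse, with the Dirichlet or the Neumann condition, and on every ellipsoid other than a round sphere. The same bound holds for hyperbolic discs, for spherical caps smaller than a hemisphere, and for a class of analytic Liouville tori. The proof rests on a B\'ezout bound for analytic curves with a logarithmic branch point, which is insensitive to semiclassical corrections.
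\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a compact Riemannian surface, with the Dirichlet or the Neumann condition if it has a boundary, and let
$$
m_\Sigma(\lambda)=\dim\ker(\Delta+\lambda)
$$
be the multiplicity of $\lambda$ in its spectrum. Weyl's law gives $m_\Sigma(\lambda)=O(\lambda^{1/2})$, and this order is attained by the round sphere and by the hemisphere. We study the growth of $m_\Sigma(\lambda)$ for the classical surfaces on which variables separate, beginning with the ellipse.

For the disc the answer is known. Bourget's hypothesis, proved by Siegel \cite{Si}, says that Dirichlet multiplicities are at most $2$. Its proof combines the recurrence relation of Bessel functions with the transcendence of their zeroes, and the same ingredients bound the multiplicities of the clamped disc \cite{LM,MR}. No comparable recurrence is available for the Mathieu functions which govern the ellipse.

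Hillairet and Judge \cite{HJ} proved that a generic ellipse has simple spectrum. This leaves open what happens for a prescribed ellipse. The bounds known to us for a prescribed surface of this kind come from estimates of the remainder in Weyl's law for separable problems (see \cite{Ku,CdV,KMS}). They are powers of $\lambda$, typically $\lambda^{1/3}$. The natural question is whether $m_\Sigma(\lambda)=O(\lambda^\epsilon)$ for every $\epsilon>0$, as on the square flat torus. We answer it positively for ellipses and non-spherical ellipsoids, with a power of $\log\lambda$ in place of $\lambda^\epsilon$.

Put $M=\sqrt\lambda$. After separation of variables, $m_\Sigma(\lambda)$ counts common eigenvalues of two Sturm--Liouville problems. By the Bohr--Sommerfeld rules, these give points of $\ZZ^2$ extremely close to a plane curve $S_M$ of size $M$. The determinant method of Bombieri and Pila \cite{BP} places such points on a few algebraic curves of degree $O(\log M)$. One then needs a B\'ezout bound, that is, a bound for the number of intersections of $S_M$ with these curves. This scheme is familiar for rational points of a fixed transcendental curve \cite{Pi,CoP,Ma}. Lattice points on a phase curve were also used by Mangoubi and Weller Kadets \cite{MW} to study common roots of Legendre polynomials.

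The difficulty here is that $S_M$ is not a dilate of a fixed curve. It contains a number of semiclassical corrections which grows with $M$, and these could a priori bring it very close to an algebraic curve. We use a single property, shared by all the corrections: continuation around a certain singular value of the separation constant adds a period $D$ to $S_M$. One can make about $\log M$ turns at a small cost in hyperbolic distance. A polynomial which is small on all the resulting branches $S_M+jD$ is small on an open subset of $\CC^2$, and so has small coefficients.

\smallskip
\noindent Our results are as follows.
\begin{itemize}
\item[(1)] We prove a B\'ezout bound for families of curves with such a logarithmic branch point (Proposition \ref{prop:bezout}), and we deduce that they pass near few lattice points (Theorem \ref{thm:lattice}).
\item[(2)] We show that two analytic Sturm--Liouville problems with large parameter $M$, each having an unstable equilibrium, share $O(\log^9M)$ eigenvalues, unless their classical actions satisfy an affine relation (Theorem \ref{thm:common}).
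\item[(3)] We treat spheroids and geodesic discs, for which the branch point lies outside the classical range (Theorem \ref{thm:revolution}).
\item[(4)] We conclude that $m_\Sigma(\lambda)=O(\log^9\lambda)$ for the surfaces listed in the abstract (Theorem \ref{thm:main}).
\end{itemize}
We do not prove that these multiplicities are bounded, and that question remains open.

\smallskip
Section \ref{sec:curves} contains (1) and involves no spectral theory. Sections \ref{sec:SL} and \ref{sec:rev} contain (2) and (3). The application (4) is given in Section \ref{sec:surfaces}.

\section{Analytic curves with a logarithmic branch point}\label{sec:curves}

Throughout the paper $M$ is a large real parameter and $L=\log M$. The word \emph{fixed} means independent of $M$, and $c,C$ denote fixed positive constants which may change from line to line. We use the maximum norm on $\CC^n$ and the hyperbolic metric $2|dz|/(1-|z|^2)$ on the unit disc $\DD$.

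\subsection{Logarithmic families}

Fix a small $\rho>0$. For $0<\varepsilon<\rho$ consider the rectangle
$$
\Pi(\varepsilon)=\{\tau\in\CC:\ \log\varepsilon<\re\tau<\log\rho,\ |\im\tau|<L^2\}.
$$

\begin{defn}
Let $a\in\RR$, and let $S$ be a germ of holomorphic map to $\CC^n$ at one of the points $a\pm\rho/3$. We say that $S$ \emph{winds around $a$ down to $\varepsilon$} if $M^{-C}\le\varepsilon\le M^{-c}$ and the germ $\tau\mapsto S(a\pm e^\tau)$ at $\log(\rho/3)$ extends holomorphically to $\Pi(\varepsilon)$, with $|S|<M^2$.
\end{defn}

\begin{defn}\label{def:log}
Let $J=(a_-,a_+)$ be a fixed bounded interval. A family of real analytic maps $S=S_M:(a_-+\varepsilon_-,a_+-\varepsilon_+)\to\RR^2$, where $\varepsilon_\pm$ depend on $M$, is a \emph{logarithmic family} if the following conditions hold for large $M$.
\begin{itemize}
\item[(L1)] Each compact subinterval of $J$ has a fixed complex neighbourhood to which $S$ extends, with $|S|\le CM$.
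\item[(L2)] The map $S$ winds around $a_\pm$ down to $\varepsilon_\pm$.
\item[(L3)] There are a fixed $a_*\in\RR$ and a fixed finite chain of discs, leading from a point of $J$ to a point $s_*=a_*\pm\rho/3$, along which $S$ continues with $|S|\le CM$. The resulting germ winds around $a_*$ down to some $\varepsilon_*$. On $\Pi(\varepsilon_*)$, replacing $\tau$ by $\tau+4\pi i$ adds to $S$ a map $D(s)$ which is holomorphic for $|s-a_*|<\rho$.
\item[(L4)] On a fixed disc $B$ centred at $s_*$, this branch of $S$ and the map $D$ satisfy $S/M\to I$ and $D/M\to\delta$ uniformly, and
$$
\det\big(I'(s)+t\delta'(s),\,\delta(s)\big)\not\equiv0\quad\text{on }B\times\CC .
$$
\end{itemize}
\end{defn}

We may and do take the radius of $B$ smaller than $\rho/100$.

\begin{remark}\label{rem:line}
Suppose that $\delta\not\equiv0$ and that the determinant in (L4) vanishes identically. Then $\det(\delta',\delta)=0$, so $\delta$ has a constant direction. Also $\det(I',\delta)=0$, so $I(B)$ lies in an affine line.
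\end{remark}

\subsection{A B\'ezout bound}

In the rest of this section $S$ is a logarithmic family.

\begin{notation}
Put $d=\lceil20L\rceil$ and $N=(d+1)^2$. Let $\mathcal P$ be the set of complex polynomials in two variables, of degree at most $d$ in each variable, whose largest coefficient has modulus $1$.
\end{notation}

\begin{lem}\label{lem:lower}
For every $P\in\mathcal P$ there are $s\in B$ and an integer $0\le j\le 2d$ such that $|P(S(s)+jD(s))|\ge e^{-Cd}$.
\end{lem}

\begin{proof}
Let $\mu$ be the supremum of these quantities. For $s\in B$, the polynomial $t\mapsto P(S(s)+tD(s))$ has degree at most $2d$. On $|t|\le1$, the Lagrange polynomials with nodes $0,\dots,2d$ are bounded by
$$
\frac{(2d+1)!}{j!\,(2d-j)!}\le(2d+1)4^d .
$$
Hence $|P(S(s)+tD(s))|\le e^{Cd}\mu$ on $B\times\DD$.

The maps $(s,t)\mapsto(S(s)+tD(s))/M$ converge on $B\times\DD$ to a map whose Jacobian is non-zero at some point, by (L4). Their derivatives converge too, locally uniformly. By the inverse function theorem, their images contain a fixed polydisc for large $M$. The polynomial $z\mapsto P(Mz)$ is bounded by $e^{Cd}\mu$ on this polydisc. By Cauchy's estimates its coefficients are at most $e^{Cd}\mu$, with a new constant $C$. One of them has modulus at least $1$.
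\end{proof}

Let $X$ be the Riemann surface of all germs obtained from $S$ by continuation along paths which stay in a fixed large disc and on which $|S|<M^2$. The variable $s$ and the map $S$ are holomorphic on $X$. Since $s$ is bounded, $X$ is hyperbolic. We regard
$$
J'=[a_-+3\varepsilon_-,\,a_+-3\varepsilon_+]
$$
as a subset of $X$. Let $Y\subset X$ be the set of germs of $S+jD$ at points of $B$, for $0\le j\le2d$.

\begin{lem}\label{lem:dist}
In the hyperbolic metric of $X$, the arc $J'$ has length at most $CL$, and every point of $J'$ is within $4\log L+C$ of every point of $Y$.
\end{lem}

\begin{proof}
The discs and rectangles of Definition \ref{def:log} map holomorphically to $X$, and these maps do not increase hyperbolic lengths. Thus the part of $J'$ at distance at least $\rho/3$ from $a_\pm$ has bounded length, and so has a fixed path along the chain in (L3).

Each rectangle has width $W$ with $cL\le W\le CL$. Call a point $\tau$ of the rectangle \emph{inner} if $|\im\tau|\le 600L$ and $\tau$ is at Euclidean distance at least $1$ from the vertical sides. The two remaining parts of $J'$, and the set $Y$, are images of inner points. At inner points the hyperbolic density is at most $2$, which gives the first assertion.

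Using an inscribed disc of diameter $W$, we see that an inner point is within $\log W$ of the vertical axis of the rectangle. Along this axis the density is at most $4/W$. Hence two inner points of one rectangle are within $2\log L+C$ of each other. A path from $J'$ to $Y$ has to cross at most two rectangles.
\end{proof}

\begin{prop}\label{prop:bezout}
Let $\varpi:\DD\to X$ be a universal covering with $\varpi(0)\in J'$, let $P\in\mathcal P$, and put $f=P\circ S\circ\varpi$. Then $f$ has at most $CL^6$ zeroes $z_j$ in $|z|<3/4$, counted with multiplicity, and
$$
|f(z)|\ge\exp(-CL^6)\prod_j|z-z_j|\qquad\text{for }|z|\le1/2 .
$$
\end{prop}

\begin{proof}
The function $F=f/(NM^{4d})$ is bounded by $1$. By Lemmas \ref{lem:lower} and \ref{lem:dist}, there is $y\in\DD$ with
$$
1-|y|\ge cL^{-4},\qquad |F(y)|\ge\exp(-CL^2).
$$
Write $\max_{|z|\le1/2}|F|=|F(z_0)|=e^{-b}$. The three circles theorem gives $\log|F(y)|\le-b(1-|y|)$, so $b\le CL^6$.

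The Blaschke factor of $\DD$ attached to a zero $z_j$ has modulus at most $10/11$ at $z_0$. Hence there are at most $Cb$ such zeroes. Now divide $F$ by the Blaschke product of the disc $|z|<3/4$ with zeroes $z_j$. The quotient has no zero in that disc, is bounded there by $1$, and has modulus at least $e^{-b}$ at $z_0$. By Harnack's inequality its modulus is at least $e^{-Cb}$ for $|z|\le1/2$. Each factor of the product has modulus at least $\frac23|z-z_j|$, and the result follows.
\end{proof}

\subsection{Lattice points near a logarithmic family}

\begin{thm}\label{thm:lattice}
For a logarithmic family $S$, the set
$$
\mathcal E=\{s\in J':\ \dist(S(s),\ZZ^2)\le\exp(-L^8)\}
$$
is covered by at most $CL^7$ intervals of length $M^{-2}$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:dist}, $J'$ is covered by $CL$ hyperbolic balls of radius $1$ centred on $J'$. It suffices to cover the part of $\mathcal E$ in one ball by $CL^6$ intervals. Choose $\varpi$ sending $0$ to the centre of the ball, and write $S$ for $S\circ\varpi$. Every point in question has a lift $z$ with $|z|\le1/2$. Let $n(z)\in\ZZ^2$ be the lattice point nearest to $S(z)$.

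We use an interpolation determinant, as in \cite{BP,La}. Let $\phi_1,\dots,\phi_N$ be the monomials of degree at most $d$ in each variable, and take any $N$ of the lifts, say $u_1,\dots,u_N$. The function
$$
t\longmapsto\det\big(\phi_i(S(tu_j))\big)_{i,j}
$$
is holomorphic for $|t|<2$ and bounded by $N!\,M^{4dN}$. Expanding its rows in Taylor series shows that it vanishes at $0$ to order at least $N(N-1)/2$. By Schwarz's lemma and the choice of $d$, its modulus at $t=1$ is at most
$$
2^{-N(N-1)/2}\,N!\,M^{4dN}<1/2 .
$$
Replacing each $S(u_j)$ by $n(u_j)$ changes the determinant by at most $\exp(CL^4-L^8)$. The new determinant is an integer, so it is zero. Consequently some $P\in\mathcal P$ vanishes at all the points $n(z)$.

At each of our lifts we now have $|P(S(z))|\le\exp(CL^2-L^8)$. By Proposition \ref{prop:bezout}, $|P(S(z))|\ge\exp(-CL^7)$ whenever $|z|\le1/2$ and $z$ is at distance at least $M^{-3}$ from all the $z_j$. So every lift is within $M^{-3}$ of one of these $CL^6$ zeroes. Finally $s\circ\varpi$ is bounded, hence uniformly Lipschitz on $|z|\le3/4$.
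\end{proof}

\section{Common eigenvalues of two Sturm--Liouville problems}\label{sec:SL}

\subsection{Profiles and their levels}

For an increasing real analytic function $U$ on $[0,\ell]$, consider the equation
\begin{equation}\label{eq:SL}
\psi''+M^2q\,\psi=0,\qquad q=U-E,
\end{equation}
with the Dirichlet or the Neumann condition at each end. We call $E$ a \emph{level} of $U$ if there is a non-zero solution. Levels are real, simple, and smaller than $U(\ell)$. From now on $E$ is restricted to a fixed large disc. The classical action is
$$
A(E)=\int_0^\ell\max(U(x)-E,0)^{1/2}\,dx .
$$

\begin{lem}\label{lem:weyl}
An interval $[E_1,E_2]$ contains at most
$\frac M\pi\big(A(E_1)-A(E_2)\big)+CL$ levels.
\end{lem}

\begin{proof}
Eigenfunctions for distinct levels have distinct numbers of interior zeroes. So it is enough to show that a real solution of \eqref{eq:SL} has $\frac M\pi A(E)+O(L)$ zeroes. Where $q\le M^{-2}$ it has $O(1)$ zeroes, by Sturm's comparison theorem. On the interval where $q\ge M^{-2}$, the angle $\theta=\arg(\psi'+iM\sqrt q\,\psi)$ satisfies
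$$
\theta'=M\sqrt q+\frac{q'}{4q}\sin2\theta .
$$
The zeroes are the points where $\theta\in\pi\ZZ$, and $\theta'>0$ at these points. Since $q$ is monotone, $\int|q'|/q=O(L)$ on this interval.
\end{proof}

\begin{defn}
The function $U$ is a \emph{profile} if $U'>0$ on $(0,\ell)$, if $U'(0)=0<U''(0)$, and if $U-U(\ell)$ vanishes at $\ell$ to order $1$ or $2$. Its \emph{end values} are $\alpha=U(0)$ and $\beta=U(\ell)$. The \emph{order} $p$ of an end value $a$ is the order of vanishing of $U-a$ at the corresponding end.
\end{defn}

The value $\alpha$ is the energy of an unstable equilibrium. Since $-2A'(E)$ is the integral of $(U-E)^{-1/2}$ over $\{U>E\}$, we have
\begin{equation}\label{eq:logslope}
A'(E)\sim(8U''(0))^{-1/2}\log|E-\alpha|\qquad(E\to\alpha).
\end{equation}

\begin{notation}
Put $k=\lceil2L^8\rceil$. For an end value $a$ of order $p$, put
$$
\varepsilon_a=(C_0k/M)^{2p/(p+2)},
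$$
where $C_0$ is a large constant. Put also $\varepsilon(E)=\min(|E-\alpha|,|E-\beta|)$.
\end{notation}

\begin{remark}\label{rem:bad}
The function $A$ is H\"older continuous of exponent $1/2$. For small $\varepsilon$, with $p$ the order of $\beta$, one has
$$
A(\alpha-\varepsilon)-A(\alpha+\varepsilon)\le C\varepsilon\log(1/\varepsilon),\qquad
A(\beta-\varepsilon)\le C\varepsilon^{(p+2)/2p}.
$$
By Lemma \ref{lem:weyl}, an interval of length $M^{-2}$ contains $O(L)$ levels, and there are $O(L^9)$ levels within $3\varepsilon_a$ of an end value $a$.
\end{remark}

\subsection{Approximate solutions of the Riccati equation}

The logarithmic derivative of a solution of \eqref{eq:SL} satisfies $R'+R^2+M^2q=0$. Given a branch of $\sqrt q$, we define
$$
R_0=iM\sqrt q,\qquad R_{j+1}=R_0\,\big(1-R_j'/R_0^2\big)^{1/2},
$$
with the principal square root in the second formula. We estimate these iterates on shrinking discs, in the manner of \cite{Ne}.

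\begin{lem}\label{lem:riccati}
Let $q$ be holomorphic for $|z-z_0|<2r$, and suppose that $|q-q(z_0)|\le\frac12|q(z_0)|$ there. Put $\mu=M|q(z_0)|^{1/2}$ and assume that $\mu r\ge32k$. Then $R=R_k$ is defined for $|z-z_0|<r$, and there
$$
|R-R_0|\le16/r\le|R_0|/2,\qquad|R'+R^2+M^2q|\le2^{-k}\mu^2 .
$$
\end{lem}

\begin{proof}
Let $e_j$ be the supremum of $|R_j'-R_{j-1}'|$ on the disc of radius $r(3k-j)/2k$, with $R_{-1}=0$. Cauchy's estimate gives $e_0\le4\mu/r$. Suppose that $e_i\le2^{-i}e_0$ for $i\le j<k$. On the $j$-th disc we then have
$$
|R_j'|,\ |R_{j-1}'|\le8\mu/r\le|R_0|^2/2 .
$$
So $R_{j+1}$ is defined there, and $|R_{j+1}-R_j|\le2e_j/\mu$. Cauchy's estimate gives $e_{j+1}\le4ke_j/(\mu r)\le e_j/2$, which completes the induction. Summing the differences gives the first bound. The second follows from the identity $R_k'+R_k^2+M^2q=R_k'-R_{k-1}'$.
\end{proof}

The germ of $R$ depends only on the germ of $R_0$. It depends holomorphically on $E$, and the construction commutes with complex conjugation.

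For a profile $U$ and $z$ in a thin fixed neighbourhood of $[0,\ell]$, the hypothesis on $q$ holds with
\begin{equation}\label{eq:r}
r(z)=c\min\big(|q(z)|^{1/2},\,|q(z)|/|U'(z)|\big).
\end{equation}
Given $c_1>0$, and for $C_0$ large enough, the lemma applies whenever
\begin{equation}\label{eq:adm}
|E-\alpha|\ge\varepsilon_\alpha,\qquad|E-\beta|\ge\varepsilon_\beta,\qquad|q(z)|\ge c_1\varepsilon(E).
\end{equation}
Indeed, let $a$ be the end value nearest to $E$. If its order is $2$, then $|U'|^2\le C|U-a|\le C|q|$, so $\mu r\ge cM|q|\ge cC_0k$. If its order is $1$, then $\mu r\ge cM|q|^{3/2}\ge cC_0k$.

\subsection{The quantum action}

The next proposition is a Bohr--Sommerfeld rule of high accuracy. Such rules, and their behaviour near an unstable equilibrium, are classical (see \cite{Ol,Vo,CP}). We include a proof because we need uniform estimates in the complex domain.

\begin{prop}\label{prop:action}
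Let $U$ be a profile, and let $J$ be $(-\infty,\alpha)$ or $(\alpha,\beta)$. There is a real analytic function $S$, defined at the points $E\in J$ with $|E-a|>\varepsilon_a$ for both end values $a$, with the following properties.
\begin{itemize}
\item[(i)] If such a point $E$ is a level, then $\dist(S(E),\ZZ)\le\exp(-L^8)$.
\item[(ii)] Each point of $J$ has a fixed complex neighbourhood to which $S$ extends, and on which $S/M\to\frac2\pi A$ uniformly.
\item[(iii)] The function $S$ winds around each finite end $a$ of $J$ down to $\varepsilon_a$.
\item[(iv)] For $a=\alpha$, replacing $\tau$ by $\tau+4\pi i$ adds to $S$ a function $D(E)$, holomorphic for $|E-\alpha|<\rho$, and $D/M\to\delta\not\equiv0$ uniformly.
\end{itemize}
\end{prop}

\begin{proof}
We first define a path $\gamma_E$ from $0$ to $\ell$. For $E<\alpha$ it is the segment $[0,\ell]$. For $\alpha<E<\beta$, let $Z$ be the inverse function of $U$. It is holomorphic and univalent for $|w-E|<c\,\varepsilon(E)$. By Koebe's distortion theorem there is a small fixed $c_0$ such that
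\begin{equation}\label{eq:koebe}
|(w-E)Z''(w)/Z'(w)|\le1\quad\text{for }|w-E|\le c_0\varepsilon(E).
\end{equation}
In the segment $[\alpha,\beta]$, replace the part $|w-E|<c_0\varepsilon(E)$ by the upper half-circle, and let $\gamma_E$ be the image of this path under $Z$. In both cases choose $\sqrt q$ continuous on $\gamma_E$ and positive at $\ell$. We take $c_1$ in \eqref{eq:adm} much smaller than $c_0$.

For $b\in\{0,\ell\}$, put $\nu_b=0$ if the condition at $b$ is Dirichlet's, and $\nu_b=1$ if it is Neumann's. Define
$$
T(E)=\int_{\gamma_E}R\,dz+\nu_\ell\log\frac R{R_0}(\ell)-\nu_0\log\frac R{R_0}(0),
\qquad S=\frac2\pi\im T .
$$

\smallskip
\emph{Proof of (i).} We claim that there is $z_*\in\gamma_E$ such that $\phi=\re\int R_0\,dz$ is non-decreasing along both parts of $\gamma_E$ issuing from $z_*$. On a real segment where $q>0$, the function $\phi$ is constant. On the real segment where $q<0$ we have $R_0<0$, so $\phi$ increases towards the left. On the half-circle, with $\theta=\arg(w-E)\in[0,\pi]$,
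$$
\frac{d\phi}{d\theta}=-M\re\big((w-E)^{3/2}Z'(w)\big).
$$
By \eqref{eq:koebe}, the argument of $(w-E)^{3/2}Z'(w)$ increases with $\theta$, from $0$ to $3\pi/2$. So $\phi$ first decreases and then increases, and the claim follows.

On the path we have $|Z'(w)|\le C\varepsilon(w)^{-1/2}$. Hence, by \eqref{eq:r},
\begin{equation}\label{eq:length}
\int_{\gamma_E}\frac{|dz|}{r(z)}\le C\int\Big(\frac1{|w-E|}+\frac1{(|w-E|\,\varepsilon(w))^{1/2}}\Big)|dw|\le CL .
\end{equation}

Let $H$ solve \eqref{eq:SL} with $H(z_*)=1$ and $H'(z_*)=R(z_*)$. The difference $g=H'/H-R$ vanishes at $z_*$ and satisfies
$$
g'=-(2R+g)g-(R'+R^2+M^2q).
$$
As long as $|g|\le1$, the claim and \eqref{eq:length} bound the integrating factor of this equation by $M^C$. Lemma \ref{lem:riccati} then gives
\begin{equation}\label{eq:g}
|g|\le M^C2^{-k}.
\end{equation}
By continuity, $H$ does not vanish on $\gamma_E$ and \eqref{eq:g} holds on all of $\gamma_E$.

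The number $H'(\ell)/H(\ell)$ is not real, so $\re H$ and $\im H$ span the real solutions on $[0,\ell]$. If $E$ is a level, a real eigenfunction is therefore $\im(\omega H)$ for some $\omega\ne0$. The boundary conditions say that $\omega H^{(\nu_0)}(0)$ and $\omega H^{(\nu_\ell)}(\ell)$ are real. Thus
$$
\im\Big(\int_{\gamma_E}(R+g)\,dz+\nu_\ell\log(R+g)(\ell)-\nu_0\log(R+g)(0)\Big)\in\pi\ZZ .
$$
At both ends $|R|\ge1$, and $R_0$ is real or purely imaginary. It follows that $\dist(S(E),\ZZ)\le M^C2^{-k}\le\exp(-L^8)$.

\smallskip
\emph{Proof of (ii).} For $E$ near a fixed $E_0\in J$, Cauchy's theorem allows us to replace $\gamma_E$ by $\gamma_{E_0}$. Then $T$ extends to a fixed disc around $E_0$, on which $T/M\to i\int_{\gamma_{E_0}}\sqrt q\,dz$. For real $E$ this limit has imaginary part $A(E)$. The extension of $S$ is
\begin{equation}\label{eq:reflect}
S(E)=\frac1{\pi i}\Big(T(E)-\overline{T(\bar E)}\Big).
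\end{equation}

\smallskip
\emph{Proof of (iii).} Let $a$ have order $p$. At the corresponding end of $[0,\ell]$, choose a holomorphic coordinate $\zeta$, positive inside the interval, such that $U-a=\pm\zeta^p$. Write $E-a=\pm\sigma^p$ with the same sign, so that $q=\pm(\zeta^p-\sigma^p)$. For small $\sigma>0$ the path $\gamma_E$ consists, up to orientation, of three pieces:
\begin{itemize}
\item the path $\sigma\gamma$, where $\gamma$ is a fixed path from $0$ to $2$ avoiding the $p$-th roots of unity;
\item the segment from $2\sigma$ to a fixed small $\zeta_1>0$;
\item a fixed real segment.
\end{itemize}
For complex $\sigma=e^{\tau/p}$ we keep this description. The second piece becomes the spiral on which $\log\zeta$ varies linearly from $\log2+\tau/p$ to $\log\zeta_1$, and $\sqrt q$ is continued in $\tau$. If $\rho$ is small, \eqref{eq:adm} holds on the whole path for $\log\varepsilon_a<\re\tau<\log\rho$. So $T$ is holomorphic in this strip. Since $|R|\le CM$, it satisfies $|T|\le CM(1+|\im\tau|)$.

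This also covers the interval $E<\alpha$. Indeed, for $a=\alpha$ and $\im\tau=-\pi$ we have $\sigma=-i|\sigma|$. The first two pieces then lie in the fourth quadrant and pass to the right of $\sigma$. They can be deformed to a real segment while \eqref{eq:adm} holds, so we recover the function $T$ defined for $E<\alpha$. Now (iii) follows from \eqref{eq:reflect}.

\smallskip
\emph{Proof of (iv).} Here $p=2$, and $\sqrt q=\zeta(1-\sigma^2/\zeta^2)^{1/2}$ is single-valued for $|\zeta|\ge2|\sigma|$. Replacing $\tau$ by $\tau+4\pi i$ only adds a clockwise turn to the spiral. It therefore subtracts from $T$ the period
$$
\Omega(E)=\oint_{|\zeta|=\zeta_1}R\,dz ,
$$
which is holomorphic for $|E-\alpha|<\rho$. By \eqref{eq:reflect} it adds to $S$ the function $D(E)=\frac i\pi\big(\Omega(E)+\overline{\Omega(\bar E)}\big)$. By the residue theorem, with $\frac{dz}{d\zeta}(0)>0$,
$$
\frac{\Omega(E)}M\longrightarrow i\oint\sqrt q\,dz=\pi\,\frac{dz}{d\zeta}(0)\,(E-\alpha)+O\big((E-\alpha)^2\big).
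$$
Hence $\delta\not\equiv0$.
\end{proof}

\subsection{Counting common levels}

We use an index to distinguish the data of two profiles.

\begin{thm}\label{thm:common}
Let $U_1,U_2$ be profiles with $\alpha_1+\alpha_2\ge0$. Assume that the curve
\begin{equation}\label{eq:curve}
s\longmapsto\big(A_1(s),A_2(-s)\big),\qquad-\beta_2<s<\beta_1,
\end{equation}
contains no straight segment. Then there are at most $CL^9$ numbers $s$ such that $s$ is a level of $U_1$ and $-s$ is a level of $U_2$.
\end{thm}

\begin{proof}
Such numbers lie in $(-\beta_2,\beta_1)$. The points $-\alpha_2\le\alpha_1$ cut this interval into two or three open intervals. Let $J$ be one of them, and put $S(s)=(S_1(s),S_2(-s))$, with $S_1,S_2$ given by Proposition \ref{prop:action}.

We check that $S$ is a logarithmic family. Condition (L1) follows from (ii). At an end of $J$, each component of $S$ either is holomorphic in a fixed disc, by (ii), or winds around that end, by (iii). This gives (L2). At least one end of $J$ is $\alpha_1$ or $-\alpha_2$, and we take it for $a_*$. Then (iv) gives (L3) with $\delta\not\equiv0$; a component of $D$ is zero if the corresponding component of $S$ is holomorphic at $a_*$. Finally (L4) follows from Remark \ref{rem:line} and the assumption on \eqref{eq:curve}.

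By (i) and Theorem \ref{thm:lattice}, the numbers to be counted in $J'$ lie in $CL^7$ intervals of length $M^{-2}$. By Remark \ref{rem:bad}, there are $O(L^8)$ of them, and $O(L^9)$ more outside the intervals $J'$.
\end{proof}

\section{Spheroids and geodesic discs}\label{sec:rev}

On a surface of revolution, let $\varphi$ be the angle and let $2\pi\sqrt w$ be the length of a parallel. We consider the metrics $w\,(dx^2+d\varphi^2)$, where $0<w\le\beta$ and
$$
dx=G(w)\,dw,\qquad G(w)=\frac1{2w}\sqrt{\frac{1-\chi w}{1-\kappa w}},
$$
in the following two cases.
\begin{itemize}
\item[(a)] Half of the spheroid with semi-axes $1,1,h$, where $h\ne1$. Here $\kappa=\beta=1$ and $\chi=1-h^2$. We put $a_*=1/\chi$.
\item[(b)] A geodesic disc of radius $t$ in curvature $\kappa=\pm1$. Here $\chi=0$. If $\kappa=1$, we assume $t<\pi/2$, and $\beta=\sin^2t$. If $\kappa=-1$, then $\beta=\sinh^2t$. We put $a_*=1/\kappa$.
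\end{itemize}
In both cases $a_*\notin[0,\beta]$, and near $a_*$
\begin{equation}\label{eq:G}
G(w)=(w-a_*)^{\pm1/2}\,G_*(w),
\end{equation}
with $G_*$ holomorphic and $G_*(a_*)\neq0$.

Let $Z$ be a primitive of $G$, and let $U:(-\infty,\ell]\to(0,\beta]$ be its inverse. A function $\psi(x)e^{\pm im\varphi}$ has eigenvalue $M^2$ exactly when $\psi$ satisfies \eqref{eq:SL} with $E=m^2/M^2$. Near $\ell$ the function $U$ behaves like a profile, and $\beta$ has order $2$ in case (a) and order $1$ in case (b).

\begin{thm}\label{thm:revolution}
In cases (a) and (b), there are at most $CL^8$ integers $m\ge0$ for which \eqref{eq:SL}, with $E=m^2/M^2$, has a non-zero bounded solution satisfying the Dirichlet or the Neumann condition at $\ell$.
\end{thm}

\begin{proof}
Fix the boundary condition. Put $\alpha=0$, $\varepsilon_0=(C_0k/M)^2$ and $J=(0,\beta)$, and define $\varepsilon_\beta$ as before.

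\smallskip
\emph{The ends of $J$.} There are $O(k)$ integers $m$ with $E<3\varepsilon_0$. For $m\ge1$ a bounded solution is square integrable, so $E<\beta$ is an eigenvalue of $M^{-2}\partial_x^2+U$. Inserting Neumann conditions at $Z(\beta/2)$ does not decrease the number of eigenvalues above $\beta-3\varepsilon_\beta$, and the half-line on the left contributes none. By Lemma \ref{lem:weyl} on $[Z(\beta/2),\ell]$, this number is $O(k)$. It remains to count the integers with $E\in J'$.

\smallskip
\emph{Quantization.} Since $Z(w)-\frac12\log w$ is holomorphic at $0$, the function $U$ extends to a left half-plane as a holomorphic function of $e^{2z}$ with a simple zero. Suppose that $E$ is nearer to $0$ than to $\beta$ and that \eqref{eq:adm} holds. Then $|U|\le C|q|$, so Lemma \ref{lem:riccati} applies with $r=c$, because $\mu r\ge cM|E|^{1/2}\ge cC_0k$. If $E$ is nearer to $\beta$, we use \eqref{eq:r}.

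Define $\gamma_E$ as before, but starting at $x_E=Z(E/2)$. Define $T$ without the term at the left end, and put $S_1=\frac2\pi\im T$. We still have $\int_{\gamma_E}|dz|/r\le CL$, so the construction of $H$ and the estimate \eqref{eq:g} are unchanged.

Let $\psi=\im(\omega H)$ be a bounded eigenfunction. Since $q<0$ to the left of $x_E$, we have $\psi\psi'\ge0$ at $x_E$. At that point $R$ is real and $R\le-1$. Writing $\theta=\arg(\omega H(x_E))$, we get
$$
0\le\sin\theta\,\big(R\sin\theta+\im(e^{i\theta}g)\big),
$$
and so $|\sin\theta|\le|g(x_E)|$. This replaces the boundary condition at the left end. As before we obtain $\dist(S_1(E),\ZZ)\le\exp(-L^8)$.

Put $S(E)=(S_1(E),M\sqrt E)$. If this is a logarithmic family, Theorem \ref{thm:lattice} finishes the proof, since an interval of length $M^{-2}$ contains at most two of the numbers $m^2/M^2$. Condition (L1), and (L2) at $\beta$, are proved as in Proposition \ref{prop:action}.

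\smallskip
\emph{Winding around $0$.} Join $\gamma_E$ to its complex conjugate at $x_E$, where $R$ is real. This gives
$$
S_1(E)=\frac1{\pi i}\Big(\int_{\Gamma}R\,G(w)\,dw+\nu_\ell\Big[\log\frac R{R_0}\Big]_\Gamma\Big).
$$
Here $\Gamma$ is a loop in the $w$-plane which runs from $\beta$ towards $E$, turns once around $E$, and returns. The branch of $\sqrt q$ is continued along $\Gamma$, and the bracket is the difference of the values at its two ends.

For small $E=e^\tau$, let $\Gamma$ follow a fixed real segment, then a logarithmic spiral to $3E/2$, then the circle $|w-E|=|E|/2$, and let it return the same way. Condition \eqref{eq:adm} holds on $\Gamma$ when $|E|>\varepsilon_0$. So $S_1$ is holomorphic on $\Pi(\varepsilon_0)$ and bounded by $CML^2$. This gives (L2) at $0$.

\smallskip
\emph{The branch point.} Choose a fixed simple arc which goes from $\beta$ to $\beta/2$ along the real axis, then through the upper half-plane to $a_*+\zeta_1$, with $\zeta_1>0$ small, and then along the real axis towards $a_*$. Move $E$ along this arc from $\beta/2$ to $s_*=a_*+\rho/3$, and let $\Gamma$ follow the arc up to a small circle around $E$. On these loops Lemma \ref{lem:riccati} applies with a fixed radius $r$. Thus $S$ continues along a fixed chain of discs, on each of which $S/M$ converges uniformly.

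Now let $E=a_*+\sigma$, with $\sigma=e^\tau$. Let $\Gamma$ follow the fixed arc to $a_*+\zeta_1$, then a logarithmic spiral to $a_*+3\sigma/2$, then the circle $|w-E|=|\sigma|/2$, and let it return the same way. On the spiral and the circle, $|q|$ is comparable to $|w-a_*|\ge|\sigma|/2$. By \eqref{eq:G} and Koebe's theorem we can take $r=c|w-a_*|^{3/2}$ in Lemma \ref{lem:riccati}, so that $\mu r\ge cM|\sigma|^2$. Also $|RG|\le CM$ there. Hence $S$ winds around $a_*$ down to $M^{-1/3}$.

Replacing $\tau$ by $\tau+4\pi i$ adds two turns to the spiral. After two turns, both $G$ and $\sqrt q$ return to their initial branches. The spiral is travelled twice, in opposite directions and with opposite branches of $\sqrt q$. Let $R^\pm$ be the functions $R$ attached to these two branches. Then $S_1$ increases by
$$
D_1(E)=\frac1{\pi i}\int(R^+-R^-)\,G(w)\,dw ,
$$
where the integral is taken twice around $|w-a_*|=\zeta_1$. This function is holomorphic for $|\sigma|<\rho$. The component $M\sqrt E$ is unchanged, so (L3) holds with $D=(D_1,0)$.

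The limit $\delta_1$ of $D_1/M$ is a non-zero constant multiple of
$$
\frac1{2\pi i}\oint\sqrt{w-E}\,G(w)\,dw .
$$
By the residue theorem, this integral equals $-\frac18G_*(a_*)\sigma^2+O(\sigma^3)$ if the sign in \eqref{eq:G} is $+$, and $-\frac12G_*(a_*)\sigma+O(\sigma^2)$ if it is $-$. So $\delta_1\not\equiv0$. The determinant in (L4) equals $-\delta_1(E)/(2\sqrt E)$, which proves (L4).
\end{proof}

\section{Surfaces with small multiplicities}\label{sec:surfaces}

We can now combine Theorems \ref{thm:common} and \ref{thm:revolution}.

\begin{thm}\label{thm:main}
Let $\Sigma$ be one of the following surfaces, with the Dirichlet or the Neumann condition if it has a boundary:
\begin{enumerate}
\item a plane domain bounded by a non-circular ellipse;
\item an ellipsoid in $\RR^3$ which is not a sphere;
\item a geodesic disc in the hyperbolic plane, or a spherical cap smaller than a hemisphere;
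\item a torus $\RR^2/(2\ell_1\ZZ\times2\ell_2\ZZ)$ with metric
$$(U_1(x)+U_2(y))(dx^2+dy^2),$$
where each $U_i$ is positive, even and analytic, and has exactly two critical points in a period, both non-degenerate.
\end{enumerate}
Then there is a constant $C_\Sigma$ such that
$$
m_\Sigma(\lambda)\le C_\Sigma\log^9\lambda\qquad\text{for all }\lambda\ge2 .
$$
\end{thm}

\begin{proof}
We may rescale the metric and assume that $M=\sqrt\lambda$ is large. For geodesic discs, expand in Fourier series in $\varphi$ and apply Theorem \ref{thm:revolution}. For spheroids, do the same after splitting the eigenspace by parity with respect to the equator.

In the remaining cases, split the eigenspace by parity with respect to the coordinate reflections. We will see that a fundamental domain is a rectangle $[0,\ell_1]\times[0,\ell_2]$ with metric $(U_1(x)+U_2(y))(dx^2+dy^2)$, where $U_1,U_2$ are profiles. An eigenfunction in a given parity class is smooth on the closed rectangle, satisfies the Dirichlet or the Neumann condition on each side, and solves
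$$
u_{xx}+u_{yy}+M^2(U_1(x)+U_2(y))\,u=0 .
$$
Expand $u$ in the eigenfunctions of \eqref{eq:SL} for $U_2$. The coefficient belonging to a level $-s$ of $U_2$ solves \eqref{eq:SL} for $U_1$ with $E=s$, together with its boundary conditions. So the dimension of the parity class is at most the number counted in Theorem \ref{thm:common}.

It remains to describe the rectangles and to check that \eqref{eq:curve} contains no segment. If it contained one, then by analyticity the ratio $A_1'(s)/A_2'(-s)$ would be a non-zero constant on one of the intervals $J$ in the proof of Theorem \ref{thm:common}.

\smallskip
\emph{Tori.} After a translation by a half-period, each $U_i$ is a profile on $[0,\ell_i]$, and $-\alpha_2<\alpha_1$. By \eqref{eq:logslope} the ratio tends to $\infty$ at $\alpha_1$ and to $0$ at $-\alpha_2$. So it is not constant on any of the three intervals.

\smallskip
\emph{Ellipses.} Place the foci at $\pm1$. The map $(x,y)\mapsto\cosh(x+iy)$ sends a rectangle $[0,\ell_1]\times[0,\pi/2]$ onto a quarter of the domain, and
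$$
U_1(x)=\sinh^2x,\qquad U_2(y)=\sin^2y .
$$

\smallskip
\emph{Ellipsoids with three distinct axes.} Let $b_1<b_2<b_3$ be the squares of the semi-axes, and put $Q(w)=4|(w-b_1)(w-b_2)(w-b_3)|/w$. In Jacobi's coordinates $w_1\in[b_2,b_3]$, $w_2\in[b_1,b_2]$ on an octant, the metric is
$$
(w_1-w_2)\Big(\frac{dw_1^2}{Q(w_1)}+\frac{dw_2^2}{Q(w_2)}\Big).
$$
Put $x=\int_{b_2}^{w_1}Q^{-1/2}$ and $y=\int_{w_2}^{b_2}Q^{-1/2}$. Since the $b_i$ are distinct, $U_1=w_1-b_2$ and $U_2=b_2-w_2$ are profiles, and $U_1''(0)=U_2''(0)$.

\smallskip
For both ellipses and ellipsoids we thus have $\alpha_1=\alpha_2=0$ and $U_1''(0)=U_2''(0)$. By \eqref{eq:logslope} the ratio tends to $1$ as $s\to0$. If it were constant on one side of $0$, the continuous function
$$
\Lambda(s)=A_1(s)+A_2(-s)
$$
would be constant on $[-\beta_2,0]$ or on $[0,\beta_1]$. Now $\Lambda(-\beta_2)$ is the Riemannian length of the side $y=\ell_2$, and $\Lambda(\beta_1)$ is that of the side $x=\ell_1$. The number $\Lambda(0)$ is the total length of the other two sides.

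For an ellipse these three numbers are the semi-minor axis, a quarter of the perimeter, and the semi-major axis. For an ellipsoid they are the quarters of the perimeters of the three principal ellipses. In both cases they are distinct, which completes the proof.
\end{proof}

\begin{remark}
The sphere and the hemisphere must be excluded, since their multiplicities have order $\sqrt\lambda$. In Section \ref{sec:rev} they are the limiting cases in which the branch point disappears: $a_*=\infty$ for the sphere and $a_*=\beta$ for the hemisphere. Likewise, the conclusion of (4) fails for the square flat torus, whose multiplicities exceed $\exp(c\log\lambda/\log\log\lambda)$ infinitely often.
\end{remark}

\begin{remark}
We have not tried to optimize the exponent $9$, and we do not control the dependence of $C_\Sigma$ on the surface. Spherical caps larger than a hemisphere are not covered by our argument.
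\end{remark}

\begin{thebibliography}{99}
\bibitem{Ku} N.~V.~Kuznetsov, Asymptotic distribution of the eigenfrequencies of a plane membrane in the case when the variables can be separated, \emph{Differ. Uravn.} 2 (1966), 1385--1402.
\end{thebibliography}

\end{document}
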